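\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,esint,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\Hs}{\mathscr H}
\newcommand{\J}{\mathbf J}
\newcommand{\T}{\mathbf T}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1.}}

\title[Rectifiability for $2\times2$ systems]{Quantitative Liouville theorem and rectifiability of the entropy dissipation for $2\times 2$ systems of conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider bounded finite entropy solutions of strictly hyperbolic, genuinely nonlinear $2\times2$ systems, with no smallness assumption. We first give a local and quantitative form of the Liouville theorem of Ancona, Marconi and Talamini. It shows that isentropic solutions are locally Lipschitz, and that finite entropy solutions have the optimal fractional differentiability $1/3$. Our main result is that the jump set $\J$ is $1$-rectifiable and carries all the entropy dissipation. Finally, for entropy solutions of a class of systems containing gas dynamics, every point outside $\J$ is a Lebesgue point. For finite entropy solutions this can fail on a set of non-$\sigma$-finite length.
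\end{abstract}
\maketitle

\section{Introduction}
This paper concerns bounded weak solutions of a system of two conservation laws
\begin{equation}\label{system}
\partial_tu+\partial_xf(u)=0,\qquad u:\Omega\to\mc U,
\end{equation}
in an open set $\Omega\subset\R^2$. The setting is that of \cite{AMT25}. The flux is smooth near $\mc U\subset\R^2$, and smooth Riemann invariants $(w,z)=(\phi_1,\phi_2)(u)$ map $\mc U$ diffeomorphically onto a rectangle $\mc W=[\underline w,\bar w]\times[\underline z,\bar z]$. Throughout, the eigenvalues of $Df$ are distinct and genuinely nonlinear:
\begin{equation}\label{gnl}
\lambda_1<\lambda_2,\qquad \partial_w\lambda_1>0,\qquad\partial_z\lambda_2>0\qquad\text{on }\mc W.
\end{equation}
Let $\mc E$ be the space of $C^2$ entropies. If $\eta\in\mc E$ has flux $q$, its production is the distribution
\[
\mu_\eta\doteq\partial_t\eta(u)+\partial_xq(u).
\]
A weak solution is an \emph{entropy solution} if $\mu_\eta\le0$ whenever $D^2\eta\ge0$ in $\mc U$. Such solutions are obtained by compensated compactness \cite{DiP83,Ser00}, a method which gives no bound on the total variation. It is expected that they nevertheless share the fine structure of $BV$ functions. We study this question in a larger class.

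\begin{defi}\label{fes}
A weak solution is a \emph{finite entropy solution} if there is a Radon measure $\nu$ on $\Omega$ such that $|\mu_\eta|\le\|\eta\|_{C^2}\,\nu$ for all $\eta\in\mc E$. We always denote by $\nu$ the least such measure, and we set
\[
\J\doteq\Big\{p\in\Omega\ \Big|\ \limsup_{r\to0}\frac{\nu(B_r(p))}r>0\Big\}.
\]
The solution is \emph{isentropic} if $\nu=0$.
\end{defi}
These are the measure $\nu$ and the set $\J$ of \cite{AMT25}. There each $\mu_\eta$ is required to be a measure, and the finiteness of $\nu$ comes through a kinetic formulation; we take it as the definition. If a uniformly convex entropy $E$ exists, every entropy solution is a finite entropy solution, because $C\|\eta\|_{C^2}E\pm\eta$ is convex.

\subsection{Related literature}
Ancona, Marconi and Talamini \cite{AMT25} proved that isentropic solutions defined on the whole plane are constant. They deduced that a finite entropy solution has vanishing mean oscillation at each point outside $\J$. They left open the rectifiability of $\J$, as well as the following expected properties of entropy solutions:
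\begin{enumerate}
\item[(1)] the measures $\mu_\eta$ are concentrated on a $1$-rectifiable set;
\item[(2)] all points outside this set are Lebesgue points;
\item[(2$'$)] all points outside this set are continuity points.
\end{enumerate}
Talamini then obtained strong continuity in time \cite{Tal25} and, through a Liouville theorem in half-planes, strong traces on Lipschitz curves \cite{Tal26}. Property (1) was proved in \cite{AMT26} for the isentropic Euler system with $\gamma=3$ away from vacuum, where each Riemann invariant solves Burgers' equation with a source. For the same system, semicontinuity properties of the Riemann invariants are shown in \cite{Gol23}. Fractional regularity was known for particular systems of gas dynamics, see \cite{Gls10,AMT26}.

Much more is known for scalar laws. The rectifiability of $\J$ is due to \cite{DOW03}. In one space dimension, (1) was proved for entropy solutions in \cite{DLR03,BM17}, and for finite entropy solutions in \cite{Mar22,AMT26}. Finite entropy solutions of Burgers' equation have $1/3$ of a derivative \cite{GP13}, and in general no more \cite{DW03}. Their non-Lebesgue points form a set of dimension at most $1$ \cite{LO18,Mar19}. An example with one non-Lebesgue point outside $\J$ is given in \cite{Mar19}.

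\subsection{Contributions of this paper}
Our first result replaces the Liouville theorem by a local estimate. We write $u_{B}$ for the average of $u$ over $B$.

\begin{thm}[quantitative Liouville theorem]\label{thmA}
There is a constant $C$, depending only on the system, such that every finite entropy solution satisfies, on concentric balls $B_r\subset B_R\subset\Omega$,
\begin{equation}\label{osc}
\fint_{B_r}|u-u_{B_r}|\le C\Big(\frac rR+\sqrt{\frac{\nu(B_R)}{r}}\Big).
\end{equation}
Moreover, for $h\in\R^2$ with $|h|\le R/4$ and for $\delta>0$,
\begin{equation}\label{besov}
\big|\{p\in B_{R/4}\mid |u(p+h)-u(p)|>\delta\}\big|\le C\big(R+\nu(B_R)\big)\frac{|h|}{\delta^3}.
\end{equation}
In particular, isentropic solutions are locally Lipschitz, with $|\nabla u(p)|\le C/\operatorname{dist}(p,\partial\Omega)$, and finite entropy solutions belong locally to $B^{1/3}_{s,\infty}$ for every $1\le s<3$.
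\end{thm}
For $\Omega=\R^2$ and $\nu=0$ this gives the Liouville theorem of \cite{AMT25}. The gradient bound is saturated by centered rarefactions. The exponent $1/3$ is optimal by \cite{DW03}, applied to two decoupled Burgers equations.

The main result settles (1), and the rectifiability of $\J$, for all systems satisfying \eqref{gnl}.

\begin{thm}\label{thmB}
For every finite entropy solution, $\J$ is countably $1$-rectifiable and $\nu(\Omega\setminus\J)=0$. Hence $\mu_\eta$ is concentrated on $\J$ for every $\eta\in\mc E$.
\end{thm}

Together with the trace theorems of \cite{Tal25,Tal26}, which are used nowhere else, this yields the same chain rule as for $BV$ solutions.

\begin{coro}\label{chain}
At $\Hs^1$-a.e.\ point of $\J$ the solution has strong traces $u^\pm$ on the two sides of $\J$. If $n$ is the unit normal pointing to the side of $u^+$, then
\[
\mu_\eta=\big(\eta(u^+)-\eta(u^-),\,q(u^+)-q(u^-)\big)\cdot n\ \Hs^1\llcorner\J\qquad\forall\,\eta\in\mc E.
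\]
\end{coro}

Our last result concerns (2). We denote by $r_1,r_2$ the eigenvectors of $Df$, normalized by $\nabla\phi_i\cdot r_i=1$.

\begin{thm}\label{thmC}
Let $u$ be a finite entropy solution, and let $\mathbf N$ be its set of non-Lebesgue points.
\begin{enumerate}
\item[(a)] The Hausdorff dimension of $\mathbf N$ is at most $1$.
\item[(b)] If $u$ is also an entropy solution, and $D^2\phi_1(r_2,r_2)$ and $D^2\phi_2(r_1,r_1)$ do not vanish in $\mc U$, then $\mathbf N\subset\J$.
\item[(c)] For two decoupled Burgers equations, there is a finite entropy solution such that $\mathbf N$ is not $\sigma$-finite for $\Hs^1$. In particular $\Hs^1(\mathbf N\setminus\J)=\infty$.
\end{enumerate}
\end{thm}

We add some comments on the scope of the results and on the origin of the tools.
\begin{itemize}
\item[-] The hypothesis in (b) says that the rarefaction curves have nonzero curvature. It holds for the genuinely nonlinear $p$-system, and for isentropic Euler with any $\gamma>1$ away from vacuum. For these systems both (1) and (2) follow. We do not prove (2) without this hypothesis, nor (2$'$), nor the endpoint $s=3$ in Theorem \ref{thmA}.
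\item[-] The solution in (c) has a constant second component. It therefore also gives a negative answer to the scalar question of \cite{LO18} on Lebesgue points outside $\J$, even up to an $\Hs^1$-null set.
\item[-] The kinetic functions of \cite{PT00,Tza03,AMT25} are known to be positive only near the graph of $w$. We superpose them with exponential weights, in the spirit of Lax's entropies \cite{Lax71}, and obtain functions with a sign everywhere.
\item[-] We take from \cite{AMT26} the use of Smirnov's theorem to construct characteristics, from \cite{Mar22} the non-crossing and envelope arguments, and from \cite{AMT25} the balance of the mass trapped between two characteristics. The nonlocal kinetic speed allows two further configurations. They are treated by new arguments in Propositions \ref{macro} and \ref{micro}.
\end{itemize}

The paper is organized in the following way. Section \ref{s2} collects preliminaries. Section \ref{s3} constructs the positive entropies, and Section \ref{s4} their characteristics. Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} are proved in Sections \ref{s5}, \ref{s6} and \ref{s7}.

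\section{Preliminaries on Entropies and Curves}\label{s2}
We write $p=(t,x)$ and $I=[\underline w,\bar w]$, and we identify functions on $\mc U$ with functions on $\mc W$. The positive constants $c,C,L$ depend only on the system. The constant $L$ is fixed and large; it will bound all speeds.

Two symmetries are used. First, the proofs need only $\lambda_1\ne\lambda_2$, so each statement about $w$ has an analogue for $z$. Second, $u(-t,-x)$ solves \eqref{system}, and this reflection reverses the sign of the entropy productions.

Entropy pairs are characterized by $q_w=\lambda_1\eta_w$ and $q_z=\lambda_2\eta_z$. Hence $\mc E$ is the separable Banach space of $C^2(\mc W)$ solutions of
\[
(\lambda_2-\lambda_1)\eta_{wz}=\partial_z\lambda_1\,\eta_w-\partial_w\lambda_2\,\eta_z .
\]
Given $(w_0,z_0)\in\mc W$, the Goursat problem with compatible $C^2$ data on $\{z=z_0\}$ and $\{w=w_0\}$ has a solution in $\mc E$, which depends continuously on the data. It is unique on each subrectangle containing $(w_0,z_0)$; see \cite[Section 9.3]{Ser00}. If a pair satisfies $q=\lambda_1\eta$ on $\{w=\xi\}$, then
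\begin{equation}\label{lag}
(\lambda_1\eta-q)(w,z)=\int_\xi^w(\eta\,\partial_w\lambda_1)(v,z)\dif v .
\end{equation}
For $b$ in the interior of $I$, let $\mc E^+_b$ be the space of entropies vanishing on $\{w\le b\}$, and $\mc E_b^-$ the space of those vanishing on $\{w\ge b\}$. Their fluxes are normalized to vanish on the same set.

From now on $u$ is a finite entropy solution. Apply the Radon--Nikodym theorem to a countable dense $\mathbb Q$-subspace of $\mc E$. This gives functionals $\Lambda_p\in\mc E^*$ of norm at most $1$, weakly$^*$ Borel in $p$, such that
\[
\mu_\eta=\Lambda_p(\eta)\,\nu\qquad\forall\,\eta\in\mc E.
\]
By \eqref{system} and the minimality of $\nu$, outside a $\nu$-null set, which we discard,
\begin{equation}\label{Lambda}
\Lambda_p(1)=\Lambda_p(u_1)=\Lambda_p(u_2)=0,\qquad\Lambda_p\neq0.
\end{equation}

A Lipschitz curve $\gamma:I_\gamma\to\R$, defined on a compact time interval, is \emph{regular} if $(t,\gamma(t))$ is a Lebesgue point of $u$ for a.e.\ $t$. We denote the Lebesgue value by $u_\gamma(t)$. By \cite[Lemma 5]{Mar22}, which holds for any bounded function, regular curves satisfy
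\begin{equation}\label{trace}
\lim_{h\to0^+}\int_{I_\gamma}\frac1h\int_{-h}^h|u(t,\gamma(t)+y)-u_\gamma(t)|\dif y\dif t=0 .
\end{equation}
We shall often use that two Lipschitz curves have the same derivative a.e.\ on the set where they coincide.

\begin{lemma}\label{balance}
Let $\alpha_i\le\beta_i$ be finitely many regular curves on intervals $[t_0,t_i]$, and suppose that
\[
U\doteq\bigcup_i\{t_0<t<t_i,\ \alpha_i(t)<x<\beta_i(t)\}\Subset\Omega .
\]
Let $\ell$ be the length of $\bigcup_i(\alpha_i(t_0),\beta_i(t_0))$. For an entropy pair with $\eta\ge0$, define the outgoing flux
\[
\mathsf F\doteq\int\sum\Big[\big(q(u_\beta)-\dot\beta\,\eta(u_\beta)\big)-\big(q(u_\alpha)-\dot\alpha\,\eta(u_\alpha)\big)\Big]\dif t .
\]
Here the sum at time $t$ runs over the components $(\alpha(t),\beta(t))$ of the slice $U(t)$; thus $\alpha$ is one of the $\alpha_i$ and $\beta$ is one of the $\beta_j$. Then $\mathsf F\le\ell\max\eta+|\mu_\eta|(\overline U)$. If $\alpha_i(t_i)=\beta_i(t_i)$ for all $i$, then also $\mathsf F\ge\ell\min\eta-|\mu_\eta|(\overline U)$.
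\end{lemma}
\begin{proof}
Let $(\eta_\eps,q_\eps)$ be a mollification of $(\eta(u),q(u))$. The function $t\mapsto\int_{U(t)}\eta_\eps\dif x$ is Lipschitz except for downward jumps at the times $t_i$, and these are absent in the second case. Its derivative is $\int_{U(t)}(\partial_t\eta_\eps+\partial_xq_\eps)\dif x$ minus the integrand of $\mathsf F$ computed with $(\eta_\eps,q_\eps)$. Integrate in time, use $\min\eta\le\eta_\eps\le\max\eta$ at time $t_0$, and let $\eps\to0$. The mollifications converge at Lebesgue points, and $\limsup_\eps\int_U|\partial_t\eta_\eps+\partial_xq_\eps|\le|\mu_\eta|(\overline U)$.
\end{proof}

\section{Positive Entropies, Kinetic Formulation}\label{s3}
\subsection{Construction of positive kernels}
Let
\[
g(w,z)\doteq\exp\int_{\underline z}^z\frac{\partial_z\lambda_1}{\lambda_2-\lambda_1}(w,y)\dif y .
\]
We call \emph{kernel} a family of entropy pairs $(\Theta[\xi],\Xi[\xi])$, $\xi\in I$, which is smooth in $(\xi,w,z)$ and equals $(g,\lambda_1g)$ on $\{w=\xi\}$. A kernel is constructed in \cite{PT00}, see also \cite[Section 3.1]{AMT25}. We fix one and denote it by $(\Theta,\Xi)$. For any kernel, any $\xi_0\in I$ and any $\rho\in C^1(I)$, differentiation shows that
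\begin{equation}\label{superpose}
\int_{\xi_0}^w\rho(\xi)\,\big(\Theta[\xi],\Xi[\xi]\big)(w,z)\dif\xi
\end{equation}
is an entropy pair, with $C^2$ norm bounded by a multiple of $\|\rho\|_{C^1}$.

\begin{lemma}\label{kernels}
There are kernels $(\Theta^+,\Xi^+)$, $(\Theta^-,\Xi^-)$ and $(H,Q)$ such that $H\ge c$ everywhere, and $\Theta^\pm[\xi]\ge c$ where $\pm(w-\xi)\ge0$. The speeds $\lambda^\pm[\xi]\doteq\Xi^\pm[\xi]/\Theta^\pm[\xi]$ satisfy
\begin{align}
\pm\big(\lambda_1-\lambda^\pm[\xi]\big)&\ge0&&\text{if }\pm\xi\le\pm w,\label{order}\\
\pm\big(\lambda^\pm[\xi']\,H[\xi]-Q[\xi]\big)&\ge c\,|\xi'-\xi|&&\text{if }\pm\xi\le\pm\xi'\le\pm w.\label{gap}
\end{align}
\end{lemma}
\begin{proof}
For $k\in\R$ set $\Theta_k[\xi]\doteq\Theta[\xi]+\int_\xi^wke^{k(v-\xi)}\Theta[v]\dif v$, and define $\Xi_k$ in the same way. By \eqref{superpose} this is a kernel. An integration by parts gives
\[
\Theta_k[\xi]=e^{k(w-\xi)}g-\int_\xi^we^{k(v-\xi)}\,\partial_v\Theta[v]\dif v .
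\]
Where $k(w-\xi)\ge0$ we therefore have
\[
\Theta_k[\xi]=e^{k(w-\xi)}\big(g+O(1/|k|)\big),\qquad\partial_w\Theta_k[\xi]=e^{k(w-\xi)}\big(kg+O(1)\big).
\]
In the same way, $\frac12(\Theta_k+\Theta_{-k})[\xi]=\cosh(k(w-\xi))\,(g+O(1/|k|))$ on all of $\mc W$. Take $(H,Q)$ to be this average, for a fixed large $k$. Then take $\Theta^\pm\doteq\Theta_{\pm k'}$, with $k'$ so large that $\Theta^\pm[\xi]\ge c$ and $\pm\partial_w\log\Theta^\pm[\xi]\ge\max|\partial_w\log H|$ where $\pm(w-\xi)\ge0$.

Inequality \eqref{order} follows from \eqref{lag}. For $\xi'\le v\le w$, the choice of $k'$ gives
\[
\frac{\Theta^+[\xi'](v,z)}{\Theta^+[\xi'](w,z)}\le\frac{H[\xi](v,z)}{H[\xi](w,z)} .
\]
So, by \eqref{lag},
\[
(\lambda_1-\lambda^+[\xi'])H[\xi]\le\int_{\xi'}^wH[\xi]\,\partial_w\lambda_1\dif v,\qquad\lambda_1H[\xi]-Q[\xi]=\int_\xi^wH[\xi]\,\partial_w\lambda_1\dif v .
\]
Subtracting and using \eqref{gnl}, we obtain \eqref{gap} with the upper sign. The lower sign is symmetric.
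\end{proof}

\subsection{Kinetic formulation}
Define $(\chi^\pm,\psi^\pm)[\xi]\doteq(\Theta^\pm,\Xi^\pm)[\xi]\,\mathbf 1_{\{\pm(w-\xi)>0\}}$ for $\xi\in I$, and extend by zero to $\xi\notin I$. Then $|\psi^\pm|\le L\chi^\pm$. For $\rho\in C^1(I)$, the entropies $\eta^\pm_\rho\doteq\int\rho(\xi)\chi^\pm[\xi]\dif\xi$ are of the form \eqref{superpose}. By the Riesz theorem there are unique numbers $n_p^\pm$ and measures $m_p^\pm$ on $I$, bounded and Borel in $p$, such that
\begin{equation}\label{riesz}
\Lambda_p(\eta_\rho^\pm)=\int_I\rho'\dif m_p^\pm+n^\pm_p\,\rho(\underline w).
\end{equation}
Set $m^\pm\doteq\nu\otimes m_p^\pm$. Testing with products, we find
\begin{equation}\label{kinetic}
\partial_t\chi^\pm[\xi](u)+\partial_x\psi^\pm[\xi](u)+\partial_\xi m^\pm=n^\pm\,\nu\otimes\delta_{\underline w}\qquad\text{in }\mathscr D'(\Omega\times\R).
\end{equation}

\subsection{Separating triples}
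\begin{defi}\label{triple}
Three entropy pairs $(\eta_i,q_i)$ form a \emph{separating triple with gap $\kappa>0$} if
\[
\eta_i\ge0,\qquad|q_i|\le L\eta_i,\qquad\eta_1\eta_3=\eta_2\eta_3=0,\qquad q_1\eta_2-q_2\eta_1\ge\kappa\eta_1 .
\]
\end{defi}
The last condition says that $\eta_1$ is transported faster than $\eta_2$. We need two constructions of such triples. The first is quantitative.

\begin{lemma}\label{levels}
Let $a<b$ belong to $I$, and let $\delta=b-a$. There is a separating triple with gap $c\delta$ such that $\eta_1\ge c$ on $\{w\ge b\}$, $\eta_3\ge c$ on $\{w\le a\}$, and $\eta_2\le C$. The triples $(\eta^j_i)$ associated with disjoint intervals $(a_j,a_j+\delta)$ satisfy $\sum_{i,j}|\mu_{\eta_i^j}|\le C\delta^{-2}\nu$.
\end{lemma}
\begin{proof}
Let $\rho_3,\rho_2,\rho_1\ge0$ have integral $1$ and $C^1$ norm at most $C\delta^{-2}$, and be supported in the first, third and last fifth of $(a,b)$ respectively. Set
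\[
\eta_1=\eta^+_{\rho_1},\qquad\eta_2=\int_{\underline w}^w\rho_2(\xi)H[\xi]\dif\xi,\qquad\eta_3=\eta^-_{\rho_3}.
\]
To obtain the gap, multiply \eqref{gap} by $\rho_1(\xi')\chi^+[\xi']\rho_2(\xi)$ and integrate. For each $i$ the functions $\rho_i^j$ have disjoint supports. Hence $\|\sum_j\pm\eta_i^j\|_{C^2}\le C\delta^{-2}$ for every choice of signs, and so $\sum_j|\Lambda_p(\eta_i^j)|\le C\delta^{-2}$.
\end{proof}

The second construction uses the cones $\mc C^\pm_{b,k}\doteq\{\eta\in\mc E_b^\pm\mid\pm\eta_w\ge k\eta\}$, for $k\ge1$.

\begin{lemma}\label{steep}
Let $a<b$ be interior points of $I$.
\begin{enumerate}
\item There is $e=e^\pm_{b,k}\in\mc E^\pm_b$ such that $\pm e_w>ke>0$ where $\pm(w-b)>0$. It can be chosen convex if $\pm D^2\phi_1(r_2,r_2)>0$ in $\mc U$.
\item Let $\eta_2\in\mc C^+_{a,1}$ be positive on $\{w>a\}$. If $k$ is large enough, then $(\eta_1,\eta_2,\eta_3)$ is separating for all $\eta_1\in\mc C^+_{b,k}$ and $\eta_3\in\mc C^-_{a,1}$.
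\end{enumerate}
\end{lemma}
\begin{proof}
(1) We treat the upper sign. Take $e=\int_b^w\rho(\xi)\Theta[\xi]\dif\xi$ with $\rho(\xi)=(\xi-b)_+^2\exp(N\xi)$. Since $\rho'\ge N\rho$,
\[
e,\ e_z,\ e_{zz}=O(\rho(w)/N),\qquad e_w=\rho(w)(g+O(1/N)),\qquad e_{ww}=\rho'(w)(g+O(1/N)).
\]
The first claim follows for large $N$. In the conserved variables, $D^2e(r_1,r_2)=0$ as for every entropy, and the chain rule gives
\[
D^2e(r_1,r_1)=\rho'(w)\big(g+O(1/N)\big),\qquad D^2e(r_2,r_2)=\rho(w)\big(g\,D^2\phi_1(r_2,r_2)+O(1/N)\big).
\]
This proves the second claim.

(2) By \eqref{lag}, every $\eta\in\mc C^\pm_{b,k}$ satisfies $\eta\ge0$ and $0\le\pm(\lambda_1\eta-q)\le C\eta/k$. Also $\lambda_1\eta_2-q_2\ge2\kappa$ on $\{w\ge b\}$, for some $\kappa>0$. Therefore
\[
q_1\eta_2-q_2\eta_1=\eta_1(\lambda_1\eta_2-q_2)-\eta_2(\lambda_1\eta_1-q_1)\ge\eta_1\big(2\kappa-Ck^{-1}\max\eta_2\big).\qedhere
\]
\end{proof}

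\section{Lagrangian Tools with Source Terms}\label{s4}
We use the following form of Smirnov's theorem \cite[Theorem C]{Smi93}.

\begin{thm}\label{smirnov}
Let $\T$ be a compactly supported $\R^d$-valued measure on $\R^d$ whose divergence is a measure. Suppose that no nonzero field $\vartheta\T$ with $0\le\vartheta\le1$ is divergence free. Then there is a finite measure $\omega$ on $C([0,1];\R^d)$, concentrated on injective Lipschitz arcs $\theta$ of constant speed, such that
\[
\T=\int\theta_\sharp(\theta'\dif s)\dif\omega(\theta),\qquad|\T|=\int\theta_\sharp(|\theta'|\dif s)\dif\omega(\theta).
\]
The images of $\omega$ under $\theta\mapsto\theta(0)$ and $\theta\mapsto\theta(1)$ are $(\operatorname{div}\T)^+$ and $(\operatorname{div}\T)^-$.
\end{thm}
The two identities imply that, for $\omega$-a.e.\ $\theta$ and a.e.\ $s$, the unit tangent $\theta'(s)/|\theta'(s)|$ equals the polar $\dif\T/\dif|\T|$ at $\theta(s)$.

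Fix concentric open balls $B\Subset B^*\Subset\Omega$, and $\varphi\in C^1_c(B^*;[0,1])$ with $\varphi=1$ on $B$. We consider two kinds of fields.
\begin{itemize}
\item[-] \emph{Kinetic case:} $\T=\T^\pm\doteq\varphi\,(\chi^\pm[\xi](u),\psi^\pm[\xi](u),m^\pm)$ in $\R^3$, and $(\chi,\psi)=(\chi^\pm,\psi^\pm)$.
\item[-] \emph{Planar case:} $\T=\varphi\,(\eta(u),q(u))$ in $\R^2$, for an entropy pair with $|q|\le L\eta$. Here $(\chi,\psi)=(\eta,q)$, and $\xi$ is to be deleted from the formulas below.
\end{itemize}

\begin{prop}\label{lagr}
Theorem \ref{smirnov} applies to $\T$. The measure $\omega$ is concentrated on a $\sigma$-compact set $\Gamma\subset\operatorname{supp}\omega$ with the following properties.
\begin{enumerate}
\item Each arc in $\Gamma$ is nondecreasing in time, and projects onto the graph of a regular $L$-Lipschitz curve $\gamma$ in $B^*$. For all but countably many $t\in I_\gamma$, the arc has a single point $(t,\gamma(t),\xi_\gamma(t))$ at time $t$. For a.e.\ $t\in I_\gamma$,
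\[
\chi[\xi_\gamma](u_\gamma)>0,\qquad\dot\gamma=\frac{\psi[\xi_\gamma](u_\gamma)}{\chi[\xi_\gamma](u_\gamma)} .
\]
\item For every Borel function $\Phi\ge0$,
\begin{equation}\label{rep}
\iint_{I_\gamma}\Phi(t,\gamma(t),\xi_\gamma(t))\dif t\dif\omega=\iiint\Phi\,\varphi\,\chi[\xi](u)\dif t\dif x\dif\xi .
\end{equation}
\item In the planar case $I_\gamma$ is not a point. The initial and final points that lie in $B$ are distributed according to $\mu_\eta^+\llcorner B$ and $\mu_\eta^-\llcorner B$ respectively.
\end{enumerate}
\end{prop}
\begin{proof}
The divergence of $\T$ is a measure, by \eqref{kinetic} or by Definition \ref{fes}. Suppose that $\vartheta\T$ is divergence free. Testing with the function $t$ shows that its nonnegative time component vanishes. Then its $x$ component vanishes too, because $|\psi|\le L\chi$. The remaining component is compactly supported and has zero $\xi$-derivative, so it is zero.

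The tangent of a.e.\ arc $(t(s),x(s),\xi(s))$ is the polar of $\T$. Hence $|x'|\le Lt'$, and $x'=(\psi/\chi)\,t'$ where $t'>0$. The change of variable $s\mapsto t(s)$ gives the equation for $\dot\gamma$, and turns the time component of the decomposition of $\T$ into \eqref{rep}. By \eqref{rep}, a.e.\ curve spends zero time at non-Lebesgue points and in the set $\{\chi=0\}$. Property (3) holds because the arcs are injective and $\operatorname{div}\T=\mu_\eta$ in $B$. Finally, $\Gamma$ is obtained by inner regularity.
\end{proof}

We write $\gamma$ also for the arc. We denote by $(\omega^\pm,\Gamma^\pm)$ the objects associated with $\T^\pm$, and by $(\omega_i,\Gamma_i)$ those associated with the members of a separating triple. By (1) and Definition \ref{triple},
\begin{equation}\label{fluxes}
\dot\gamma\,\eta_2(u_\gamma)-q_2(u_\gamma)\ge\kappa\ \text{ a.e.\ if }\gamma\in\Gamma_1,\qquad\dot\gamma\,\eta_2(u_\gamma)-q_2(u_\gamma)=0\ \text{ a.e.\ if }\gamma\in\Gamma_2\cup\Gamma_3 .
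\end{equation}
In particular, a curve of $\Gamma_1$ meets a curve of $\Gamma_2\cup\Gamma_3$ only at a null set of times.

We say that $\gamma$ \emph{overtakes} $\sigma$ if $\gamma(s)<\sigma(s)$ and $\gamma(t)>\sigma(t)$ for some $s<t$.

\begin{lemma}\label{nocross}
Let $(\Gamma,\Gamma')$ be one of the pairs $(\Gamma^+,\Gamma^-)$, $(\Gamma_2,\Gamma_1)$, $(\Gamma_1,\Gamma_3)$, $(\Gamma_3,\Gamma_1)$, $(\Gamma_2,\Gamma_3)$, $(\Gamma_3,\Gamma_2)$. No curve of $\Gamma$ overtakes a curve of $\Gamma'$. Moreover, the set of merging points
\[
\mathbf M(\Gamma,\Gamma')\doteq\big\{(t,x)\mid\exists\,\gamma\in\Gamma,\ \sigma\in\Gamma',\ s<t:\ \gamma(s)<\sigma(s),\ \gamma(t)=\sigma(t)=x\big\}
\]
is contained in countably many Lipschitz graphs.
\end{lemma}
\begin{proof}
\step1 Let $\omega,\chi,\psi$ be associated with $\Gamma$, and fix $\sigma\in\Gamma'$. The function
\[
F(u,\lambda)\doteq\int\big(\psi[\xi](u)-\lambda\chi[\xi](u)\big)_+\dif\xi
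\]
is continuous, and $F(u_\sigma,\dot\sigma)=0$ a.e. For the first pair this follows from \eqref{order}, and for the second from \eqref{fluxes}. For the others it follows from $\eta_1\eta_3=\eta_2\eta_3=0$.

If $\gamma$ overtakes $\sigma$, then $\int_{\{0<\gamma-\sigma<h\}}(\dot\gamma-\dot\sigma)_+\dif t\ge h$ for all small $h$. By Fatou's lemma, \eqref{rep} and \eqref{trace},
\[
\omega(\{\gamma\text{ overtakes }\sigma\})\le\liminf_{h\to0}\int_{I_\sigma}\frac1h\int_0^hF\big(u(t,\sigma(t)+y),\dot\sigma(t)\big)\dif y\dif t=0 .
\]
Overtaking $\sigma$ is an open condition on the arc. So no arc in $\operatorname{supp}\omega$ overtakes $\sigma$.

\step2 For a merging point we can choose $s$ rational, and a rational $y$ with $\gamma(s)<y<\sigma(s)$. Take two merging points $(t,x)$ and $(t',x')$ with the same $(s,y)$ and with $t\le t'$. By Step 1 their curves satisfy
\[
\gamma'(t)\le\sigma(t)=x=\gamma(t)\le\sigma'(t).
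\]
Since $\gamma'(t')=\sigma'(t')=x'$, we obtain $|x-x'|\le L(t'-t)$.
\end{proof}

\begin{lemma}\label{collision}
Let $\gamma_j\in\Gamma_1$ and $\sigma_j\in\Gamma_3$, $j=1,\dots,N$, be defined on $[t_0,t_0+\tau]$, and satisfy $\gamma_1\le\sigma_1\le\gamma_2\le\dots\le\sigma_N$ there. If $U$ is the union of the regions between $\gamma_j$ and $\sigma_j$, then
\[
N\kappa\tau\le\max\eta_2\sum_j|\sigma_j(t_0)-\gamma_j(t_0)|+|\mu_{\eta_2}|(\overline U).
\]
The same holds on $[t_0-\tau,t_0]$ if the order of the curves is reversed.
\end{lemma}
\begin{proof}
For a.e.\ $t$ all the inequalities between the curves are strict. By \eqref{fluxes}, the outgoing flux of $\eta_2$ is at least $N\kappa\tau$, so Lemma \ref{balance} gives the claim. The last statement follows by reflection.
\end{proof}

\section{Quantitative Liouville Theorem}\label{s5}
\begin{proof}[Proof of Theorem \ref{thmA}]
It suffices to prove both estimates for $w$. We center the balls at the origin, and take $B=B_{3R/4}$ and $B^*=B_{7R/8}$. For $a<b$ in $I$ we write $\delta=b-a$ and use the triple of Lemma \ref{levels}.

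\step1 Let $\tau=R/(8+8L)$. We may assume $r\le\tau$, since otherwise \eqref{osc} is trivial. Set
\[
V\doteq\min\big\{|B_r\cap\{w\ge b\}|,\ |B_r\cap\{w\le a\}|\big\}.
\]
We claim that, for suitable constants $C_0$ and $C_1$,
\begin{equation}\label{weak2}
\delta>C_0\,r/R\quad\Longrightarrow\quad V\le C_1\,r\,\delta^{-2}\nu(B_R).
\end{equation}
By \eqref{rep}, for $i=1,3$ the curves of $\Gamma_i$ that meet $B_r$ have measure at least $cV/r$. Those with an endpoint in $B$ have measure at most $C\delta^{-2}\nu(B_R)$. Suppose that $V>C_1r\delta^{-2}\nu(B_R)$, with $C_1$ large. Then there are $\gamma\in\Gamma_1$ and $\sigma\in\Gamma_3$ that meet $B_r$ and have no endpoint in $B$.

These curves are defined on $[-\tau,\tau]$, they do not cross, and $|\gamma(0)-\sigma(0)|\le Cr$. We apply Lemma \ref{collision} forward in time if $\gamma\le\sigma$, and backward otherwise. Since $V\le|B_r|$, we get
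\[
c\delta\tau\le Cr+C\delta^{-2}\nu(B_R)\le Cr .
\]
This proves \eqref{weak2}.

Let $w_*$ be a median of $w$ in $B_r$. Use \eqref{weak2} with $(a,b)=(w_*,w_*+\delta)$ and with $(a,b)=(w_*-\delta,w_*)$, and integrate in $\delta$. For every $\delta_0>C_0r/R$ we obtain
\[
\fint_{B_r}|w-w_*|\le\delta_0+C\,\frac{\nu(B_R)}{r\,\delta_0}.
\]
The choice $\delta_0=2C_0r/R+(\nu(B_R)/r)^{1/2}$ gives \eqref{osc}.

\step2 We turn to \eqref{besov}. Now let $\tau=M|h|/\delta$, where $M$ is a large constant; in particular $\tau\ge2|h|$. If $\tau>R/(32+32L)$, then $R^2\le CR|h|\delta^{-3}$ and there is nothing to prove. Otherwise define
\begin{gather*}
A(t)\doteq\big\{x\mid(t,x)\in B_{R/4},\ w(t,x)\ge b,\ w((t,x)+h)\le a\big\},\\
\beta(t)\doteq\sum_{i=1}^3|\mu_{\eta_i}|\big(B_R\cap([t-\tau,t+\tau]\times\R)\big).
\end{gather*}
Let $A'(t)$ be the set of $x\in A(t)$ for which some $\gamma\in\Gamma_1$ passes through $(t,x)$, some $\sigma\in\Gamma_3$ passes through $(t,x)+h$, and both are defined on $[t-\tau,t+\tau]$. By \eqref{rep}, for a.e.\ $t$ the positions of the curves of $\Gamma_i$ at time $t$ have density $\varphi\,\eta_i(u(t,\cdot))$. Together with Proposition \ref{lagr}(3), this gives $|A(t)\setminus A'(t)|\le C\beta(t)$.

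Take a maximal $4(1+L)|h|$-separated subset of $A'(t)$, and let $N$ be its cardinality. Then $|A'(t)|\le CN|h|$. The two curves associated with a point $x$ of this subset lie within $(1+L)|h|$ of $x$ at time $t$. At least $N/2$ of these pairs of curves are ordered in the same way, and by Lemma \ref{nocross} they alternate as required in Lemma \ref{collision}. Hence
\[
\tfrac N2\big(c\delta\tau-C|h|\big)\le\beta(t).
\]
For $M$ large this gives $N|h|\le C\beta(t)$, and so $|A(t)|\le C\beta(t)$.

Integrate in $t$, and sum over the levels $a\in\underline w+\delta\mathbb N$ using Lemma \ref{levels}. We obtain
\[
\big|\{p\in B_{R/4}\mid w(p)-w(p+h)\ge2\delta\}\big|\le C\tau\delta^{-2}\nu(B_R)\le C|h|\delta^{-3}\nu(B_R).
\]
Increments of the opposite sign are treated by exchanging the roles of $p$ and $p+h$.

\step3 If $\nu=0$, the Lipschitz bound follows from \eqref{osc} and Campanato's criterion. Integrating \eqref{besov} against $\delta^{s-1}\dif\delta$, with the trivial bound for $\delta\le|h|^{1/3}$, gives $\|u(\cdot+h)-u\|_{L^s(B_{R/4})}=O(|h|^{1/3})$ for $s<3$.
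\end{proof}

\section{Rectifiability and Concentration}\label{s6}
We divide the points of $\Omega$ according to the range of states seen by $\Lambda_p$. Let
\[
E_w\doteq\big\{p\mid\exists\,a<b:\ \Lambda_p\ne0\text{ on }\mc E^-_a\ \text{ and }\ \Lambda_p\neq0\text{ on }\mc E_b^+\big\},
\]
and define $E_z$ in the same way with the second Riemann invariant. These sets are Borel. Heuristically, they consist of jumps of positive size, and their complement carries the diffuse part of $\nu$. We treat the two parts separately.

\subsection{Dissipation spread over an interval of states}
\begin{prop}\label{macro}
The measure $\nu\llcorner E_w$ is concentrated on a countably $1$-rectifiable set.
\end{prop}
The difficult points are those where curves of $\Gamma_1$ end and curves of $\Gamma_3$ begin, since no merging occurs there. We shall see that such a point is the apex of a triangle bounded by a fast curve and a slow curve, and that unions of these triangles have uniformly bounded perimeter.

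\begin{proof}
\step1 We claim that for each $p\in E_w$ there is a separating triple with
\begin{equation}\label{signs}
\Lambda_p(\eta_1)\Lambda_p(\eta_2)>0,\qquad\Lambda_p(\eta_3)\ne0 .
\end{equation}
Let $a<b$ be as in the definition of $E_w$, and choose $a<a'<b'<b$. If $\eta\in\mc E_b^+$ and $N$ is large, then $\eta+Ne^+_{b',k}\in\mc C^+_{b',k}$. So $\mc E_b^+$ lies in the span of $\mc C^+_{b',k}$, and for each $k\in\mathbb N$ there is $\eta^k\in\mc C^+_{b',k}$ with $\Lambda_p(\eta^k)\neq0$. In the same way there is $\eta_3\in\mc C^-_{a',1}$ with $\Lambda_p(\eta_3)\ne0$.

The numbers $\Lambda_p(\eta^k)$ have the same sign for infinitely many $k$. Let $j$ be one of these indices, and put $\eta_2=\eta^j+\eps e^+_{a',1}$, with $\eps>0$ so small that the sign is preserved. Finally put $\eta_1=\eta^k$, for a large $k$ among these indices. The triple is separating by Lemma \ref{steep}, and the claim follows.

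The set of separating triples is separable, and \eqref{signs} is an open condition. So countably many triples serve all points of $E_w$. By reflection, it is enough to fix one triple and one ball $B$, and to consider
\[
E\doteq\{p\in B\mid\Lambda_p(\eta_1)<0,\ \Lambda_p(\eta_2)<0,\ \Lambda_p(\eta_3)\ne0\}.
\]

\step2 On $E$ the measure $\nu$ is absolutely continuous with respect to each of $\mu^-_{\eta_1}$, $\mu^-_{\eta_2}$ and $|\mu_{\eta_3}|$. By Proposition \ref{lagr}(3), $\nu$-a.e.\ $p=(t_p,x_p)\in E$ is the final point of curves $\gamma^1_p\in\Gamma_1$ and $\gamma_p^2\in\Gamma_2$, and an endpoint of a curve $\sigma_p\in\Gamma_3$. We discard the other points. By Lemma \ref{nocross} we may also discard those in
\[
\mathbf M(\Gamma_1,\Gamma_3)\cup\mathbf M(\Gamma_3,\Gamma_1)\cup\mathbf M(\Gamma_2,\Gamma_1).
\]
At a remaining point, $\sigma_p$ must start at $p$; otherwise it would merge there with $\gamma^1_p$. Moreover $\gamma_p^1\le\gamma_p^2$, with strict inequality for a.e.\ $t$.

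After a countable decomposition we are left with a set $E'$ and two times $t_-<t_+$ with the following property. For each $p\in E'$ we have $t_-<t_p<t_+$, the curves $\gamma^1_p,\gamma_p^2$ are defined on $[t_-,t_p]$, and $\sigma_p$ is defined on $[t_p,t_+]$. We restrict the curves to these intervals. We will show that $E'$ lies in a continuum of finite length.

\step3 Let $P\subset E'$ be finite, and let
\[
U\doteq\bigcup_{p\in P}\{t_-<t<t_p,\ \gamma_p^1(t)<x<\gamma_p^2(t)\}.
\]
Let $N(t)$ be the number of components of $U(t)$. The left end of each component lies on a curve of $\Gamma_1$, and the right end on a curve of $\Gamma_2$. By \eqref{fluxes} and Lemma \ref{balance},
\[
\kappa\int N(t)\dif t\le\operatorname{diam}(B^*)\max\eta_2+|\mu_{\eta_2}|(\overline{B^*}).
\]
The part of $\partial U$ in $\{t>t_-\}$ lies in finitely many $L$-Lipschitz graphs, and for a.e.\ $t$ it has at most $2N(t)$ points at time $t$. Hence
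\begin{equation}\label{perimeter}
\Hs^1(\partial U)\le\operatorname{diam}(B^*)+2\sqrt{1+L^2}\int N(t)\dif t,
\end{equation}
which is bounded independently of $P$.

\step4 Let $p\in P$. The graph of $\gamma_p^1$ lies in $\overline U$, because $\gamma^1_p<\gamma_p^2$ a.e. We claim that the graph of $\sigma_p$ does not meet $U$. Otherwise $\gamma^1_{p'}(s)<\sigma_p(s)<\gamma^2_{p'}(s)$ for some $p'\in P$ and $s<t_{p'}$. By Lemma \ref{nocross}, $\sigma_p$ stays between these two curves until they meet at $p'$. Then $p'\in\mathbf M(\Gamma_1,\Gamma_3)$, which was excluded. In particular $p\in\partial U$.

Fix a rectangle $\mc R=[t_-,t_+]\times[-X,X]$ with $B^*\subset\{|x|<X\}$, and let $K=\partial U\cup\partial\mc R$. Suppose that $p$ and $\partial\mc R$ lie in different components of the compact set $K$. By Zoretti's theorem \cite[Chapter VI]{Why42}, there is then a Jordan curve in the interior of $\mc R$ which surrounds $p$ and is disjoint from $K$. The graphs of $\gamma_p^1$ and of $\sigma_p$ both join $p$ to $\partial\mc R$, so the Jordan curve meets both. It therefore meets $\overline U$ and the complement of $U$. Being connected, it meets $\partial U$, a contradiction.

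Thus $P$ is contained in a continuum in $\mc R$ whose length, by \eqref{perimeter}, is bounded independently of $P$. Let $P$ increase to a dense subset of $E'$. By the theorems of Blaschke and Go\l\k ab, a subsequence of these continua converges to a continuum of finite length, which contains $E'$. Such a continuum is countably $1$-rectifiable. For these three facts see \cite[Chapter 3]{Fal85}.
\end{proof}

\subsection{Dissipation located at a single state}
\begin{lemma}\label{jet}
For $p\notin E_w\cup E_z$ there are a state $v_p=(w_p,z_p)\in\mc W$, Borel in $p$, and numbers $\alpha_w(p),\alpha_z(p)$, not both zero, such that
\[
\Lambda_p(\eta)=\alpha_w(p)\,\eta_{ww}(v_p)+\alpha_z(p)\,\eta_{zz}(v_p)+\text{a linear combination of }\eta(v_p),\ \eta_w(v_p),\ \eta_z(v_p).
\]
Moreover,
\begin{equation}\label{atom}
m_p^\pm(\{w_p\})=\pm\,\alpha_w(p)\,g(v_p).
\end{equation}
\end{lemma}
\begin{proof}
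Let $w_p\doteq\sup\{b\mid\Lambda_p\ne0\text{ on }\mc E_b^+\}$, with $w_p=\underline w$ if there is no such $b$. Then $\Lambda_p$ vanishes on $\mc E^+_b$ for $b>w_p$. Since $p\notin E_w$, it also vanishes on $\mc E_a^-$ for $a<w_p$. Define $z_p$ in the same way.

Suppose that $\eta,\eta_w,\eta_z,\eta_{ww},\eta_{zz}$ vanish at $v_p$. The Goursat data of $\eta$ on the two segments through $v_p$ can be approximated in $C^2$ by data that vanish near $v_p$. Split such data into four pieces, one on each side of $v_p$. By uniqueness for the Goursat problem, each of the four solutions belongs to one of the spaces annihilated by $\Lambda_p$. Hence $\Lambda_p(\eta)=0$, and the representation follows by linear algebra. If $\alpha_w(p)=\alpha_z(p)=0$, the identities in \eqref{Lambda} force $\Lambda_p=0$, which is excluded.

Finally, $\partial_{ww}\eta^\pm_\rho=\pm\rho'(w)g+O(\|\rho\|_\infty)$, while the other four quantities are $O(\|\rho\|_\infty)$ for $\eta=\eta_\rho^\pm$. Apply \eqref{riesz} to a sequence $\rho_j\to0$ uniformly, with $\rho_j'\to\mathbf 1_{\{w_p\}}$ pointwise and boundedly. This gives \eqref{atom}.
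\end{proof}

\begin{prop}\label{micro}
The restriction of $\nu$ to $\{p\notin E_w\cup E_z\mid\alpha_w(p)\ne0\}$ is concentrated on countably many Lipschitz graphs.
\end{prop}
We will find two characteristics arriving at a typical point $p$: one in $\Gamma^+$, from levels above $w_p$, and one in $\Gamma^-$, from levels below $w_p$. For Burgers' equation the first is faster, and so it comes from the left. For systems the speeds depend on the whole state, and the opposite order has to be ruled out. We show that it can occur only countably many times along each characteristic.

\begin{proof}
By reflection it suffices to consider the set $S\doteq\{p\in B\setminus(E_w\cup E_z)\mid\alpha_w(p)<0\}$, which is Borel by \eqref{atom}. We prove that $\nu$-a.e.\ point of $S$ belongs to $\mathbf M(\Gamma^+,\Gamma^-)$. Lemma \ref{nocross} then concludes the proof.

\step1 For $\gamma\in\Gamma^+$ and $h>0$, consider the tube $Z_h(\gamma)\doteq\{(s,y)\in B^*\mid s\in\operatorname{int}I_\gamma,\ |y-\gamma(s)|\le h\}$. Define
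\[
D_\gamma(t)\doteq\lim_{\eps\to0}\ \liminf_{j\to\infty}\ j\,\nu\big(Z_{1/j}(\gamma)\cap\{|s-t|<\eps\}\big).
\]
If $(s,y)\in Z_h(\gamma)$, then $|\gamma(t)-y|<2h$ for $t$ close to $s$. So Fatou's lemma and \eqref{rep} give, for every $(s,y)$,
\[
\omega^+(\{\gamma\mid(s,y)\in Z_h(\gamma)\})\le\liminf_{\eps\to0}\frac1\eps\int_s^{s+\eps}\omega^+(\{|\gamma(t)-y|<2h\})\dif t\le Ch .
\]
By Fubini's theorem and Fatou's lemma,
\[
\int\liminf_jj\,\nu(Z_{1/j}(\gamma))\dif\omega^+(\gamma)\le C\nu(B^*)<\infty .
\]
The integrand bounds $\sum_tD_\gamma(t)$. Hence, for $\omega^+$-a.e.\ $\gamma$, the set $\{D_\gamma>0\}$ is countable.

\step2 Let $G\doteq\{(p,w_p)\mid p\in S\}\subset\R^3$. This set is Lebesgue null. By \eqref{atom}, the polar of $\T^\pm$ on $G$ is $(0,0,\mp1)$, and the projection of $|\T^\pm|\llcorner G$ on the plane is equivalent to $\nu\llcorner S$.

Call a time \emph{exceptional} for an arc if it is an endpoint of $I_\gamma$, or the arc has more than one point at that time, or (for arcs in $\Gamma^+$) $D_\gamma$ is positive there. Almost every arc has countably many exceptional times. At a given time an arc meets $G$ at most once, since $G$ is a graph over the plane. Therefore, for $\omega^\pm$-a.e.\ arc $\theta$ and a.e.\ $s$ with $\theta(s)\in G$, the time $t(s)$ is not exceptional and $\theta'(s)$ is a positive multiple of $(0,0,\mp1)$. For such $s$, we have $\pm(\xi(s')-\xi(s))>0$ and $t(s')<t(s)$ whenever $s'<s$ is close to $s$.

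Now use the decomposition of $|\T^\pm|$ in Theorem \ref{smirnov}. It shows that through $\nu$-a.e.\ $p=(t_p,x_p)\in S$ pass curves $\gamma\in\Gamma^+$ and $\sigma\in\Gamma^-$ such that $t_p\in\operatorname{int}I_\gamma$, $D_\gamma(t_p)=0$, and, for some $\eps>0$,
\begin{equation}\label{sandwich}
w(u_\sigma)<\xi_\sigma<w_p<\xi_\gamma<w(u_\gamma)\qquad\text{a.e.\ in }(t_p-\eps,t_p).
\end{equation}

\step3 Suppose that such a point $p$ is not in $\mathbf M(\Gamma^+,\Gamma^-)$. Then $\sigma\le\gamma$ on $(t_p-\eps,t_p)$, and by \eqref{sandwich} the inequality is strict a.e. For small $h>0$, let $t_h$ be the last time before $t_p$ at which $\gamma-\sigma=h$. Then $t_h\to t_p$ as $h\to0$, and the region
\[
U_h\doteq\{t_h<t<t_p,\ \sigma(t)<x<\gamma(t)\}
\]
has its closure in $Z_h(\gamma)$.

Apply Lemma \ref{balance} to $U_h$ and to the pair $(H,Q)=(H[w_p],Q[w_p])$. By \eqref{gap} and \eqref{sandwich},
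\[
Q(u_\gamma)-\dot\gamma\,H(u_\gamma)\le0\le Q(u_\sigma)-\dot\sigma\,H(u_\sigma)\qquad\text{a.e.}
\]
So $\mathsf F\le0$: the positive entropy $H$ can only enter $U_h$ through its sides. Since $U_h$ closes at $p$, the second inequality of Lemma \ref{balance} gives
\[
ch\le|\mu_H|(\overline{U_h})\le C\,\nu\big(Z_h(\gamma)\cap\{t_h\le s\le t_p\}\big)
\]
for all small $h$. Thus $D_\gamma(t_p)>0$, a contradiction.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thmB}]
By Lemma \ref{jet}, Propositions \ref{macro} and \ref{micro}, and their analogues for $z$, the measure $\nu$ is concentrated on a countably $1$-rectifiable Borel set $\Sigma$. We compare $\Sigma$ with $\J$ using the density estimates of \cite[Theorem 2.56]{AFP00}. On $\J\setminus\Sigma$ the upper density of $\nu$ is positive, and this set is $\nu$-null, so $\Hs^1(\J\setminus\Sigma)=0$. On $\Sigma\setminus\J$ the density is zero, and this set is $\sigma$-finite for $\Hs^1$, so $\nu(\Sigma\setminus\J)=0$.
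\end{proof}

\begin{proof}[Proof of Corollary \ref{chain}]
We use two results of Talamini on finite entropy solutions under \eqref{gnl}. Solutions on a half-plane $\{t\ge t_0\}$ are continuous in time with values in $L^1_{loc}$ \cite[Theorem 1.1]{Tal25}. At $\Hs^1$-a.e.\ point of a Lipschitz graph $\{x=\gamma(t)\}$, the blow-ups of $u$ converge in $L^1_{loc}$ to a function that is constant on each side of the tangent line \cite[Theorem 1.8]{Tal26}.

Each $\mu_\eta$ is the divergence of a bounded field, so it vanishes on $\Hs^1$-null sets \cite{CF99}. By Theorem \ref{thmB}, $\nu=\vartheta\,\Hs^1\llcorner\J$ with $\vartheta>0$. At $\Hs^1$-a.e.\ $p\in\J$, the blow-ups of $\nu$ and of $\mu_\eta$ converge to $\vartheta(p)\Hs^1\llcorner\ell_p$ and $\vartheta(p)\Lambda_p(\eta)\Hs^1\llcorner\ell_p$, where $\ell_p$ is the approximate tangent line. By \eqref{besov}, the blow-ups of $u$ are precompact in $L^1_{loc}$. Each limit is a finite entropy solution with productions $\vartheta(p)\Lambda_p(\eta)\Hs^1\llcorner\ell_p$.

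Since $\Lambda_p\ne0$, continuity in time excludes $\ell_p=\{t=0\}$. So $\J$ is covered, up to an $\Hs^1$-null set, by countably many Lipschitz graphs $\{x=\gamma(t)\}$. The traces therefore exist, and computing the production of the blow-up limit gives the formula.
\end{proof}

\section{Lebesgue Points}\label{s7}
\begin{proof}[Proof of Theorem \ref{thmC}(a)]
We follow the reasoning of \cite{LO18}. Fix $\eps>0$, and suppose that $\nu(B_R(p))\le R^{1+3\eps}$ for all small $R$. With $r=R^{1+\eps}$, estimate \eqref{osc} bounds the mean oscillation on $B_r(p)$ by $Cr^{\eps/(1+\eps)}$. This is summable over dyadic radii, so $p$ is a Lebesgue point. The remaining points form a set of locally finite $\Hs^{1+3\eps}$ measure, by \cite[Theorem 2.56]{AFP00}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}(b)]
Let $p\notin\J$; we may assume $p=0$. Letting $r\to0$ in \eqref{osc} with $R/r$ fixed and large, we see that the mean oscillation vanishes at $p$. So it suffices to show that the averages $w_{B_r}$ converge. Suppose instead that
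\[
\liminf_{r\to0}w_{B_r}<a'<a<b<\limsup_{r\to0}w_{B_r}.
\]
By Lemma \ref{steep}, the triple $(e^+_{b,k},e^+_{a,1},e^-_{a,k})$ is separating for large $k$, and one of $\eta_1,\eta_3$ can be taken convex. Assume first that $\eta_1$ is convex, and take $B$ centered at the origin. Since $\mu_{\eta_1}\le0$, almost no curve of $\Gamma_1$ starts in $B$. The set $\{w>b\}$ has positive measure in every ball centered at the origin. By \eqref{rep}, there are thus curves of $\Gamma_1$ which pass arbitrarily close to the origin and extend backward in time out of $B$.

Fix a large $M$, and let $r\to0$ along a sequence with $w_{B_r}<a'$. Let $B'$ be the ball with center $(0,-r/2)$ and radius $r/(8+8L)$. Since the mean oscillation vanishes, $w<(a+a')/2$ on most of $B'$. So the curves of $\Gamma_3$ that meet $B'$ have measure at least $c'r$, with $c'>0$ independent of $r$. Those with an endpoint in $B_{CMr}$ have measure $o(r)$, because $0\notin\J$. Hence some $\sigma\in\Gamma_3$ is defined on $[-2Mr,2Mr]$ and satisfies $-r<\sigma(0)<-r/4$.

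Choose $\gamma\in\Gamma_1$ as above, so close to the origin that $0<\gamma(t_0)-\sigma(t_0)<2r$ at some time $|t_0|<r$. Lemma \ref{collision}, applied on $[t_0-Mr,t_0]$, gives
\[
\kappa Mr\le2r\max\eta_2+o(r).
\]
This is false if $M>2\max\eta_2/\kappa$. If $\eta_3$ is the convex entropy, we exchange the roles of $\Gamma_1$ and $\Gamma_3$ and center $B'$ at $(0,r/2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}(c)]
Take $f(w,z)=(w^2/2,z^2/2)$, $\mc U=[0,3]\times[4,5]$, $\Omega=(-2,2)^2$ and $z\equiv4$. We obtain $w$ as a limit of functions $w_n=\partial_xY_n$, where $Y_n$ is a continuous piecewise affine solution of
\begin{equation}\label{HJ}
\partial_tY+\tfrac12(\partial_xY)^2=0\qquad\text{a.e.}
\end{equation}
Maxima and minima of such solutions are again solutions. Each $w_n$ is a piecewise constant weak solution of Burgers' equation. Its measure $\nu$ has mass at most $C\mc D(w_n)$, where $\mc D(w)$ is the integral of $|w^+-w^-|^3$ over the jump set.

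\step1 For $0<\delta<1/4$ and $\tau>0$, the function
\[
F(t,y)\doteq\max\Big\{-\tfrac{\delta^2\tau}2,\ \min\big\{0,\ \delta\operatorname{dist}(y,\delta\tau\mathbb Z)-\tfrac{\delta^2t}2\big\}\Big\}
\]
solves \eqref{HJ}. It is constant for $t\le0$ and for $t\ge2\tau$. The set $\{F_y=\delta\}$ consists of the parallelogram
\[
P=\{0<y<\delta\tau/2,\ 0<t-2y/\delta<\tau\}
\]
and of its translates by $\delta\tau\mathbb Z$ in $y$. The set $\{F_y=-\delta\}$ is its mirror image.

We call $F(t-t_*,x-st)$ a \emph{row} of speed $s$ starting at time $t_*$, and we call the corresponding parallelograms \emph{cells}. If we add rows of speed $s$, active in disjoint time strips, to an affine solution of slope $s$, we get a solution of \eqref{HJ}. We need two properties of cells.

First, near the closure of a cell the solution is obtained from its affine expression $A$ in the cell by four successive maxima and minima with affine solutions, one for each side. Replacing $A$ by a uniformly close solution therefore gives a new solution of \eqref{HJ}, which differs from the old one only near that cell.

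Second, $P$ contains $\{t\}\times[\delta\tau/8,3\delta\tau/8]$ whenever $|t-\tau|<\tau/4$. If $s\ge1$, the $x$ coordinate of this segment moves by at least $\tau/2$ as $t$ varies, which is more than twice the period $\delta\tau$. So every closed interval of length $\delta\tau/4$ is the $x$-projection of horizontal segments lying in two different cells of a prescribed sign. This length is half the horizontal width of a cell.

\step2 Choose a non-convergent sequence $s_n\in[1,2]$ with $0<\delta_n\doteq|s_{n+1}-s_n|\le1/(n+5)$. Along with $Y_n$ we construct a finite family $\mc S_n$ of closed horizontal segments of equal length $\ell_n$. Each segment lies in a cell of width $2\ell_n$ on which $w_n=s_n$, and these cells have disjoint closures. We start from an affine solution $Y_0$ of slope $s_0$, with $\Omega$ as the only cell and $\mc S_0=\{\{0\}\times[-1,1]\}$.

Given $Y_n$, take a small $\tau$ such that $\ell_n$ is an integer multiple of $\ell_{n+1}\doteq\delta_n\tau/4$. In each cell, and for each time at which the cell contains a segment of $\mc S_n$, add to $A$ a row starting at that time, with parameters $\delta_n,\tau,s_n$. This defines $Y_{n+1}$. Cut the segments of $\mc S_n$ into pieces of length $\ell_{n+1}$. Move each piece, keeping its $x$-projection, into a new cell of its row on which $w_{n+1}=s_{n+1}$. If $n$ is a power of $4$, make instead two copies of each piece, in two different cells. This defines $\mc S_{n+1}$. The total length $W_n$ of $\mc S_n$ is at most $C\sqrt{n+1}$.

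As $\tau\to0$, we have $w_{n+1}\to w_n$ in $L^1$, and the new segments lie within $O(\tau)$ of their parents. Inside a cell, a row creates at most $C\ell_n/(\delta_n\tau)$ jump segments, of length at most $C\tau$ and strength at most $2\delta_n$. Apart from these, the sides of the old cells move by $O(\tau)$, and are modified in a bounded number of segments of length $O(\tau)$. Hence, for $\tau$ small enough,
\[
\mc D(w_{n+1})\le\mc D(w_n)+C\delta_n^2W_n+2^{-n}.
\]
The increments on the right are summable.

\step3 Choose $r_n\le2^{-n}$ so that the $2r_n$-neighborhood of each segment of $\mc S_n$ lies in its cell. Choose the later values of $\tau$ so small that all descendants of a segment stay within $r_n$ of it, and that $\sum_{j\ge n}\|w_{j+1}-w_j\|_{L^1}\le2^{-n}r_n^2$. Then $w_n$ converges in $L^1$ to a weak solution $w$ with values in $[0,3]$. It is a finite entropy solution, because $\mc D(w_n)$ is bounded.

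Fix $x\in[-1,1]$. Each chain of successive descendants whose projections contain $x$ converges to a point $(t,x)$. The average of $w$ over the ball of radius $r_n$ around this point is $s_n+O(2^{-n})$, so $(t,x)\in\mathbf N$. Chains that enter different cells have different limits, and there are infinitely many doublings. Thus $\mathbf N$ has uncountably many points over each $x\in[-1,1]$.

By Eilenberg's inequality \cite[2.10.25]{Fed69}, a set that is $\sigma$-finite for $\Hs^1$ has only countably many points over a.e.\ $x$. So $\mathbf N$ is not $\sigma$-finite, whereas $\J$ is.
\end{proof}

\end{document}
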